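\documentclass[11pt]{amsart}
\usepackage{amssymb, amsthm, amsmath, enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\Si}{\Sigma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\del}{\partial}
\newcommand{\co}{\colon\thinspace}
\newcommand{\Int}{\operatorname{int}}

\begin{document}
\title[Pencils with at most two negative critical points]
{Lefschetz pencils with at most two negative critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

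\begin{abstract}
We prove that every closed, oriented, smooth, indefinite $4$-manifold with
$b_2\geq 3$ or $b_1\leq 1$ admits an achiral Lefschetz pencil with at most two
negative critical points, and we determine the minimal number exactly.
Consequently such a manifold, whatever its smooth structure, is a
compactification of a Stein surface by a surface with at most two nodes. The
proof combines contact topology with degree doubling of pencils.
\end{abstract}

\maketitle

\section{Introduction}

Lefschetz pencils are the basic example of maps whose singularities detect
smooth structures in dimension four. By theorems of Donaldson \cite{Do} and
Gompf \cite[Theorem~10.2.28]{GS}, a closed oriented $4$-manifold admits a
Lefschetz pencil exactly when it is symplectic, and there are many exotic pairs
with only one symplectic member. Motivated by this, Kalm\'ar and Stipsicz
\cite{KS} distinguished certain exotic pairs by the genera of the singular sets
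of stable maps into $\R^3$. Their obstruction comes from lower bounds on the
genus of embedded surfaces.

It is natural to ask how far an arbitrary smooth structure is from carrying a
Lefschetz pencil. The mildest relaxation allows \emph{negative} critical
points, where the usual local model holds with the opposite orientation. Harer
constructed such \emph{achiral} fibrations on $2$-handlebodies (see \cite{EF}),
and Gompf and Stipsicz found an obstruction on closed definite manifolds
\cite[Theorem~8.4.13]{GS}. Etnyre and Fuller \cite{EF} showed that every closed
oriented $4$-manifold has an achiral Lefschetz fibration after surgery on a
circle. Auroux, Donaldson and Katzarkov \cite{ADK} and Gay and Kirby \cite{GK}
obtained pencils and fibrations on the manifold itself by allowing circles of
fold singularities. Thus the known general constructions either change the
manifold or give up isolated singularities.

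Here we show that for indefinite manifolds neither is necessary, and that as a
rule one or two negative critical points are enough. Throughout, manifolds are
smooth and oriented, and $X$ is a closed connected $4$-manifold. It is
\emph{indefinite} if $b_2^+(X)>0$ and $b_2^-(X)>0$.

\begin{defn}\label{def:pencil}
A \emph{pencil} on $X$ consists of a nonempty finite set $B\subset X$ of
\emph{base points} and a smooth map $f\co X-B\to\CP^1$ with the following local
forms. Near a base point $f=z_1/z_2$ in an orientation preserving chart. Near a
critical point $f=z_1^2+z_2^2$ in suitable charts, and the point is
\emph{positive} or \emph{negative} according to whether the chart of $X$
preserves or reverses orientation. Fibers are understood to contain $B$. Let
$\mu(X)\in\Z_{\geq0}\cup\{\infty\}$ be the minimal number of negative critical
points of a pencil on $X$.
\end{defn}

So $\mu(X)=0$ if and only if $X$ is symplectic. A pencil with $q$ negative
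critical points defines an almost complex structure away from these points, for
which the fibers are complex. Its first Chern class $c\in H^2(X;\Z)$ is
characteristic, and for a regular fiber $F$ we have
\begin{equation}\label{eq:formal}
c^2=2\chi(X)+3\si(X)-4q,\qquad 2g(F)-2=F\cdot F-c\cdot F,\qquad F\cdot F=|B|,
\end{equation}
cf.\ \cite[Section~8.4]{GS}. Since $c^2\equiv\si(X)\pmod 8$, it follows that
\begin{equation}\label{eq:parity}
q\equiv 1-b_1(X)+b_2^+(X)\pmod 2.
\end{equation}
Our main result says that, apart from Gompf's theorem, this parity is the only
restriction.

\begin{thm}\label{thm:main}
Every indefinite $X$ admits a pencil. If moreover $b_2(X)\geq3$ or
$b_1(X)\leq1$, then
\[
\mu(X)=\begin{cases}
0&\text{if $X$ is symplectic,}\\
1&\text{if $b_2^+(X)-b_1(X)$ is even,}\\
2&\text{otherwise.}
\end{cases}
\]
If $b_2(X)\geq 3$, then every $q\geq1$ satisfying \eqref{eq:parity} is the
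number of negative critical points of some pencil on $X$.
\end{thm}

\begin{rem}\noindent
\begin{enumerate}
\item The formula for $\mu$ covers every smooth structure on every simply
connected indefinite $4$-manifold. For $b_2\geq 3$ the fundamental group is
arbitrary.
\item We do not determine $\mu$ for positive definite manifolds, or when
$b_2=2$ and $b_1\geq2$. For these the next theorem reduces the existence of
pencils with negative critical points to a minimal genus problem.
\end{enumerate}
\end{rem}

Theorem~\ref{thm:main} follows from a criterion valid on every $X$. It involves
the same kind of data as the invariants of \cite{KS}.

\begin{defn}
For a closed, connected, oriented surface $S$ embedded in a $4$-manifold put
$\la(S)=2g(S)-2-S\cdot S$. For $A\in H_2(X;\Z)$ with $A\cdot A>0$ let
\[
\la_X(A)=\inf\{\la(S)/m \mid m\geq1,\ [S]=mA\}\in[-\infty,\infty).
\]
A pencil has \emph{type} $(A,\kappa)$, where $\kappa\in\Z$, if its regular
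fiber $F$ satisfies $[F]=mA$ and $\la(F)=m\kappa$ for some $m\geq1$.
\end{defn}

\begin{thm}\label{thm:criterion}
Let $A\cdot A>0$ and $q\geq1$. Then $X$ admits a pencil of type $(A,\kappa)$
with exactly $q$ negative critical points if and only if
\begin{enumerate}[\rm (1)]
\item some characteristic class $c$ satisfies $c\cdot A=-\kappa$ and
$c^2=2\chi(X)+3\si(X)-4q$, and
\item $\kappa>\la_X(A)$.
\end{enumerate}
\end{thm}

The negative critical points can be put into one standard fiber, so all exotic
behavior is carried by the positive part of the pencil. We write $t_\gamma$ for
the right-handed Dehn twist along $\gamma$, and $t_\del$ for the product of
these twists along all boundary components of a surface.

\begin{thm}\label{thm:stein}
Let $X_1,\ldots,X_n$ be smooth structures on a closed, oriented, indefinite
$4$-manifold with $b_2\geq3$ or $b_1\leq1$, and let $q\in\{1,2\}$ satisfy
\eqref{eq:parity}. There is a compact surface $\Si$ containing disjoint curves
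$\gamma_1,\ldots,\gamma_q$ with connected complement such that
\begin{enumerate}[\rm (1)]
\item every $X_i$ has a pencil given by a factorization of the same mapping
class $t_\del\, t_{\gamma_1}\cdots t_{\gamma_q}$ of $\Si$ into right-handed
Dehn twists, and
\item $X_i=N\cup V_i$, where $N$ is a fixed regular neighborhood of a connected
immersed surface with $q$ double points, all negative, and $V_1,\ldots,V_n$ are
Stein fillings of one contact $3$-manifold.
\end{enumerate}
\end{thm}

For comparison, Akbulut and Matveyev \cite{AM} and Baykur \cite{Ba} split every
closed $4$-manifold into two oppositely oriented Stein domains. In
Theorem~\ref{thm:stein} the second piece is explicit. Finally, if we allow one
degenerate critical point, then only the obvious condition remains.

\begin{thm}\label{thm:cone}
If $b_2^+(X)>0$, then there is a smooth map $f\co X-B\to\CP^1$, with
$B\neq\emptyset$, which away from one point $p$ has the local forms of a pencil
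with only positive critical points. The fiber through $p$ is smooth except at
$p$, where it is the cone on a fibered link. The complement of a regular
neighborhood of this fiber is a Stein domain.
\end{thm}

Several ideas of the proof have earlier sources. Matching open books by the
theorems of Eliashberg and Giroux is the strategy of \cite{EF, Ba, GK}. The
flexibility of cobordisms with an overtwisted concave end is due to Eliashberg
(see \cite{CE}), and was applied to conical singularities by Eliashberg and
Murphy \cite{EM}. The difficulty is to stabilize an open book on the concave
side, and this is the step at which negative critical points enter in
\cite{GK}. Our key observation (Proposition~\ref{prop:stab}) is that every
positive stabilization can be realized by degree doubling, an operation studied
by Smith \cite{Sm} and Auroux and Katzarkov \cite{AK}, which creates only
positive critical points.

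Section~\ref{sec:caps} proves this stabilization result. In
Section~\ref{sec:pencils} we construct pencils on punctured manifolds and deduce
Theorems~\ref{thm:criterion} and \ref{thm:main}. Section~\ref{sec:stein}
contains the proofs of Theorems~\ref{thm:stein} and \ref{thm:cone}. An explicit
calculation with conics is left to the Appendix.

\section{Caps of open books}\label{sec:caps}

We write $\CP^1=\C\cup\{\infty\}$. An \emph{open book} on a closed connected
$3$-manifold $Y$ is given by a smooth map $\theta\co Y\to\C$ with $0$ as a
regular value, such that the binding $\theta^{-1}(0)$ is nonempty and
$\arg\theta$ is a submersion on its complement. Two such maps with the same
binding and argument differ by a smooth positive factor, and define the same
open book. The map $e^t\theta$ is a submersion on $\R\times Y$. We refer to
\cite{Et} for background on open books and contact structures.

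\begin{defn}
A \emph{Lefschetz cobordism} from $(Y_0,\theta_0)$ to $(Y_1,\theta_1)$ is a
compact connected $4$-manifold $W$ with $\del W=-Y_0\sqcup Y_1$, together with
a map $f$ to $\CP^1$ of the following kind. In the interior $f$ has the local
forms of Definition~\ref{def:pencil}, possibly with no base points. On collars
$[0,\delta)\times Y_0$ and $(-\delta,0]\times Y_1$ it equals $e^t\theta_0$ and
$e^t\theta_1$. Either end may be empty.
\end{defn}

Lefschetz cobordisms can be glued along isotopic open books. After applying the
isotopy, multiply the map on the upper cobordism by a large constant and insert
the region between two graphs in $\R\times Y$, equipped with $e^t\theta$.

Attaching a band to the page gives a Lefschetz cobordism with no critical
point, which is a $1$-handle attachment. Composing the monodromy with
$t_\gamma$ gives one with a single positive critical point, which is a
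$2$-handle attached along $\gamma$ with page framing $-1$. These standard
cobordisms are usually described with corners \cite[Section~2]{GK}. After the
corners are rounded, the flow of a lift of the radial vector field of $\C$
transverse to the boundary gives our collars. We call them \emph{elementary},
requiring in the second case that $\gamma$ be homologically nontrivial in the
page. They have no base points and omit the value $\infty$. We take $0$ to be a
regular value, and then every component of the zero set meets the upper
boundary. A positive stabilization is the composition of two elementary
cobordisms whose handles cancel.

Let $(C,f)$ be a Lefschetz cobordism from $(Y,\theta)$ to $\emptyset$. Extend
$f$ by $e^t\theta$ to $\widehat C=C\cup\bigl((-\infty,0]\times Y\bigr)$. For
$u\neq0$ the fiber $F_u\subset\widehat C$ over $u$ is compact without boundary.
Let $Q\subset C$ be the fiber over $0$. If $0$ is a regular value, then for
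small $u\neq0$ we have
\[
F_u=P\cup Q,
\]
where $P=F_u\cap\bigl((-\infty,0]\times Y\bigr)$ is a copy of the page and
$F_u\cap C$ is identified with $Q$.

\begin{defn}\label{def:cap}
We call $(C,f)$ a \emph{cap} of $\theta$ if
\begin{enumerate}[(C1)]
\item all critical points are positive, $0$ and $\infty$ are regular values,
and there are at least two base points,
\item $Q$ is connected, and
\item for $u\neq0$ every irreducible component of $F_u$ contains a base point.
\end{enumerate}
The \emph{fiber} of the cap is the closed connected surface
$F=F_\infty\subset C$.
\end{defn}

We will move critical values slightly, by local perturbations, without further
comment. This preserves the three conditions.

\begin{exa}\label{exa:bundle}
Let $C$ be the unit disk bundle of a Hermitian line bundle $L$ of degree
$b\geq2$ over a closed connected surface $F$. Let $s$ be a section with $b$
zeros, near each of which $s(z)=z$ in a local trivialization. For $w\in L_z$
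put $f(w)=s(z)/w$. This is a Lefschetz cobordism from $Y_F=-\del C$ to
$\emptyset$ with $b$ base points and no critical points. It satisfies (C1) and
(C3). The surface $Q$ consists of $b$ disks, each containing a base point.

The circle action on $Y_F$ is transverse to the pages and tangent to the
binding. Hence the open book supports the Boothby--Wang contact structure
$\xi_F$, the horizontal distribution of a connection with positive curvature.
This is the field of complex tangencies for the almost complex structure $J_F$
given by $TC\cong TF\oplus L$, and $c_1(J_F)\cdot F=-\la(F)$.
\end{exa}

We now describe degree doubling as a local modification. In $\CP^2$ with
coordinates $[x:y:w]$ put
\[
N_\tau=\{|w|^2\leq\tau^2(|x|^2+|y|^2)\}.
\]
This is a disk bundle over $\CP^1$ with projection $z=y/x$, and we write
$\ell_z$ for the line containing the fiber over $z$. Lemma~\ref{lem:model} of
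the Appendix provides a map $h$ on $N_4$ which is a pencil of conics on $N_2$
and equals the pencil of lines $x/w$ outside $N_3$.

\begin{lem}\label{lem:double}
Let $(C,f)$ be a cap, or the disk bundle of Example~\ref{exa:bundle}, with fiber
$F$. After multiplying $f$ by a positive constant, we can modify it in an
arbitrarily small neighborhood of $F$ to obtain a cap whose fiber
$\widetilde F$ satisfies $[\widetilde F]=2[F]$ and
$\la(\widetilde F)=2\la(F)$.
\end{lem}

\begin{proof}
Let $b=|B|$. Fix charts $(z_1,z_2)$ at the base points with $f=z_1/z_2$, and a
tubular neighborhood projection $r$ onto $F$ which in these charts is
$(z_1,z_2)\mapsto z_1$. Choose a simple branched covering $\psi\co F\to\CP^1$
of degree $b$ with $\psi=1/z_1$ near each base point. Since $b\geq2$, such a
covering exists, and the positions of its finite branch values can be
prescribed. We take them to be $0$ and nonreal numbers $z$ with $|z|<1$, such
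that each $\ell_z$ misses the base points and critical points of $h$ and is
transverse to $h^{-1}(\infty)$. The line $\ell_0$ has these properties by
Lemma~\ref{lem:model}(4).

Near $F$ define
\[
\pi=[1:\psi\circ r:1/f].
\]
At the base points this is $[z_1:1:z_2]$. Away from them $(r,1/f)$ is a product
chart near $F$. So for small $\tau$ the pair $(r,\pi)$ identifies a
neighborhood of $F$ with the pullback of $N_\tau$ by $\psi$. Multiplying $f$ by
a small positive constant, we may assume $\tau=4$. Thus $\pi$ is a holomorphic
branched covering of $N_4$ for the pulled back complex structure, and
$f=(x/w)\circ\pi$. Put $U=\pi^{-1}(N_3)$, and define $\tilde f=h\circ\pi$ on
$U$ and $\tilde f=f$ elsewhere.

By Lemma~\ref{lem:model}(1), the new map has $4b$ base points, and its new
critical points lie over $N_2$, where it is holomorphic. They are of two kinds.
The first are the unramified preimages of the nodes of the singular conics. The
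second are the ramification points over the critical points of $h|\ell_{z_0}$,
where $z_0$ is a branch value. There $h|\ell_{z_0}$ is a rational function of
degree two, so its critical point is nondegenerate, and $\del h/\del z\neq0$
because $h$ is a submersion. Substituting $z=z_0+\zeta^2$ gives a nondegenerate
holomorphic critical point. The values $0$ and $\infty$ are regular by
Lemma~\ref{lem:model}(2) and our choice of branch values. This proves (C1).

By Lemma~\ref{lem:model}(2), the zero set of $\tilde f$ in $U$ is a copy of $F$
with $b$ disks removed. It replaces the $b$ disks $Q\cap U$. Every component of
$Q$ contains one of these disks, so the new zero set $\widetilde Q$ is
connected. This is (C2).

The fiber $\widetilde F$ is the preimage of a smooth conic in $N_2$. It is a
double cover of $F$ branched at $2b$ points. Hence $[\widetilde F]=2[F]$ and
$\chi(\widetilde F)=2\chi(F)-2b$, which gives $\la(\widetilde F)=2\la(F)$.

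For (C3), let $\Gamma$ be an irreducible component of a closed fiber of
$\tilde f$. It meets $U$, since otherwise it would be a component of a fiber of
$f$ without base points. By Lemma~\ref{lem:model}(3), the pullback of
$(|x|^2+|y|^2)/|w|^2$ takes the value $\infty$ on $\Gamma$. So $\Gamma$ meets
$F=\pi^{-1}\{w=0\}$, near which both are holomorphic curves. Therefore
$\Gamma\cdot\widetilde F=2\,\Gamma\cdot F>0$. Distinct fibers meet only at base
points, so $\Gamma$ contains one.
\end{proof}

We say that a fiber has been \emph{doubled} if its homology class and its value
of $\la$ have been multiplied by the same power of $2$.

\begin{prop}\label{prop:stab}
If $C$ is a cap of $\theta$, then $C$ is also a cap of every positive
stabilization of $\theta$, with doubled fiber.
\end{prop}

\begin{proof}
Let $\alpha$ be the arc along which we stabilize. We may assume that it lies in
the page $\arg\theta=0$ and that $[0,\infty]$ contains no critical values. We
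will choose the doubling so that one new vanishing cycle meets the page exactly
in $\alpha$. Then we push the boundary of $C$ across the corresponding critical
point.

\smallskip\noindent\emph{Step 1: choice of the doubling.}
By (C1) and (C2), there are disjoint arcs $a_1,a_2\subset Q$ joining the ends of
$\alpha$ to distinct base points $p_1,p_2$ and missing the other base points.
For small $u>0$ we obtain an arc
$\alpha_u=a_1\cup\alpha\cup a_2\subset F_u$. Extend this by parallel transport
to a family $\alpha_u\subset F_u$, $u\in(0,\infty]$, of arcs from $p_1$ to
$p_2$. We can arrange that near $p_1$ and $p_2$ all these arcs lie in the real
quadrant $z_1,z_2\geq0$, and that $\alpha_u=r^{-1}(\alpha_\infty)\cap F_u$ for
large $u$. Let $\Delta$ be their union.

For $\psi$ as in Lemma~\ref{lem:double}, the component of
$\psi^{-1}[0,\infty]$ through the ramification point over $0$ is an arc joining
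two distinct base points. Any two such arcs are related by an orientation
preserving diffeomorphism of $(F,B)$, whose germs at $B$ can be prescribed
compatibly with the ends of the arcs. So we may choose $\psi$ such that this
component is $\alpha_\infty$. If $U$ is small enough, then the closure of
$\Delta\cap U$ is the double cover of the real region
\[
\{[x:y:w]\in N_3\mid x,y,w\geq0\}
\]
folded along its edge in $\ell_0$. Let $\tilde f$ be the resulting cap.

\smallskip\noindent\emph{Step 2: the vanishing cycle.}
Let $R$ be the subregion given by Lemma~\ref{lem:model}(4), and let
$\widetilde R$ be its preimage in this double cover. It agrees with the closure
of $\Delta$ near $\del U$. Put
\[
T=\bigl((\Delta-U)\cup\widetilde R\bigr)\cap\{\tilde f\neq0\}.
\]
This is a smooth surface without boundary which misses the base points, and
$\tilde f\co T\to(0,\infty)$ is proper and bounded above. It has no critical
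points on $\Delta-U$. On $\widetilde R$ we use the real coordinates
$(\zeta,w)$, with $z=\zeta^2$, near the fold. By Lemma~\ref{lem:model}(4),
$\tilde f|T$ has exactly one critical point. This is a nondegenerate maximum,
say with value $u_0$, located at a critical point of $\tilde f$. Hence $T$ is
the Lefschetz thimble of this point over the segment $(0,u_0]$.

For small $u>0$ the vanishing cycle $\gamma=T\cap\tilde f^{-1}(u)$ meets $P$
exactly in $\alpha$. It meets $\widetilde Q$ in one arc $a$, which follows $a_1$
into $U$, runs along the lift of the edge $R\cap h^{-1}(0)$, and returns along
$a_2$. The circle of $\widetilde Q\cap\del U$ surrounding $p_1$ crosses $a$
exactly once. So the complement $Q'$ of an open band around $a$ in
$\widetilde Q$ is connected. It contains all the base points.

\smallskip\noindent\emph{Step 3: moving the boundary.}
Move the other critical values off $[0,u_0]$. Let $D_0$ be a small disk around
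$0$. Let $D\supset D_0$ be a thin star-shaped neighborhood of
$D_0\cup[0,u_0]$, over which $\tilde f$ has only the critical point found in
Step~2. The union of $\tilde f^{-1}(\CP^1-\Int D_0)\subset\widehat C$ and the
copies of $\widetilde Q$ over $D_0$ is $C$ with a collar added.

Since $\gamma$ misses $Q'$, the copies of $Q'$ over $D_0$ extend to a trivial
family of subsurfaces of the fibers over $D$, each containing the base points.
Let $C'$ be the union of this family and $\tilde f^{-1}(\CP^1-\Int D)$. Up to
collars, the region between $Y$ and $\del C'$ consists of two handles. One is
the $1$-handle $(\text{band around }a)\times D_0$. The other is the $2$-handle
of the positive critical point, attached along $\gamma=\alpha\cup a$. This is
exactly the cobordism of the positive stabilization along $\alpha$, and it is a
product.

The product structure identifies $C'$ with $C$, and identifies the open book on
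$-\del C'$ with the stabilization of $\theta$. The zero set of $C'$ is the
connected surface $Q'$, and its singular fibers are singular fibers of
$\tilde f$. So $C'$ is a cap.
\end{proof}

By Giroux's theorem \cite{Gi}, every contact structure is supported by an open
book, and two open books supporting isotopic contact structures have isotopic
iterated positive stabilizations. (See \cite[Theorem~14]{GG} for this
formulation, and \cite{BHH, LV} for detailed proofs.) This makes being a cap a
property of the contact structure.

\begin{cor}\label{cor:weinstein}
Suppose that $C$ is a cap of an open book supporting $(Y,\xi)$. Then, with
doubled fiber,
\begin{enumerate}[\rm (1)]
\item $C$ is a cap of every open book supporting $\xi$, and
\item if $W$ is a cobordism from $(Y',\xi')$ to $(Y,\xi)$ built from Weinstein
$1$- and $2$-handles, with $Y'$ connected and nonempty, then $W\cup C$ is a cap
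of every open book supporting $\xi'$.
\end{enumerate}
\end{cor}

\begin{proof}
First observe that gluing an elementary cobordism below a cap gives a cap. The
zero set stays connected. If the constant used in the gluing is large, the old
singular fibers are unchanged. A new vanishing cycle $\gamma\subset P$ does not
separate $P\cup Q$. Indeed, otherwise one side would miss the connected surface
$Q$, and $\gamma$ would be null-homologous in $P$. So (C3) holds.

For (1), pass to a common positive stabilization using
Proposition~\ref{prop:stab}. Then glue on the stabilization cobordisms from the
given open book, which are products.

For (2) it suffices to treat one handle. A Weinstein $1$-handle corresponds to
attaching a band to the page. The attaching knot of a Weinstein $2$-handle lies
on a page of some open book supporting $\xi'$, as a homologically nontrivial
curve $\gamma$ whose page and contact framings agree. Composing the monodromy
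with $t_\gamma$ gives an open book supporting $\xi$ \cite{Et}. In both cases
$W$ is an elementary cobordism, and we apply (1) before and after gluing it.
\end{proof}

In this situation we simply say that $C$ is a \emph{cap of $\xi$}. We will also
need the following observation.

\begin{lem}\label{lem:handles}
A cap is obtained from a tubular neighborhood $\nu(F)$ of its fiber by
attaching $2$- and $3$-handles.
\end{lem}

\begin{proof}
Take for $\nu(F)$ the union of the preimage of a small disk around $\infty$ and
small balls around the base points. Let $Q^\circ$ be $Q$ with these balls
removed. Then $C-\Int\nu(F)$ is obtained from a collar of $Y$ by adding
$Q^\circ\times D^2$ and one $2$-handle for each critical point. The connected
surface $Q^\circ$ has boundary components besides the binding, so it is obtained
from a collar of the binding by attaching bands. Thus only $1$- and $2$-handles
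occur. Turning this cobordism upside down proves the claim.
\end{proof}

\section{Pencils on $4$-manifolds}\label{sec:pencils}

We use the following results of Eliashberg. The cobordism in part (2) is built
by realizing all attaching circles as Legendrian knots in the complement of an
overtwisted disk.

\begin{thm}[\cite{El}, {\cite[Theorem~13.2]{CE}}]\label{thm:eli}\noindent
\begin{enumerate}[\rm (1)]
\item Each homotopy class of oriented plane fields on a closed $3$-manifold
contains a unique overtwisted contact structure up to isotopy.
\item Let $(W,J)$ be an almost complex cobordism from $Y_0$ to $Y_1$, built from
$1$- and $2$-handles. Let $\xi$ be an overtwisted contact structure on $Y_0$
homotopic to the complex tangencies. Then $W$ has a Weinstein structure with
these handles, with almost complex structure homotopic to $J$, which induces
$\xi$ on $Y_0$ and an overtwisted contact structure on $Y_1$. \qed
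\end{enumerate}
\end{thm}

Plane fields on $S^3$ are classified by the invariant
$d_3=\frac14(c_1^2-2\chi-3\si)$, computed on any almost complex filling
\cite{Go}. For $q\in\Z$ let $\xi_q$ be the overtwisted contact structure on
$S^3$ with $d_3=q-\frac12$.

\begin{prop}\label{prop:punctured}
Let $c$ be a characteristic class of $X$, and define $q\in\Z$ by
$c^2=2\chi(X)+3\si(X)-4q$. Suppose that $S\subset X$ is a closed connected
surface with $S\cdot S\geq2$ and $\la(S)<-c\cdot S$. Then $Z=X-\Int B^4$ is a
cap of $\xi_q$ whose fiber $F$ satisfies $[F]=2^k[S]$ for some $k$, and
$\la(F)=-c\cdot F$.
\end{prop}

\begin{proof}
Fix a spin$^c$ structure $\mathfrak s$ with $c_1(\mathfrak s)=c$ modulo torsion,
and choose $B^4$ disjoint from $S$. For a connected surface $G$ consider the
integer
\[
d(G)=\tfrac12\bigl(-c\cdot G-\la(G)\bigr).
\]
By assumption $d(S)\geq1$. Adding a tube to $G$ lowers $d(G)$ by one.

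\smallskip\noindent\emph{Step 1: removing the $1$-handles.}
Build $Z$ from $\nu(S)$ by attaching $1$-, $2$- and $3$-handles, and let $n$ be
the number of $1$-handles. Applying Lemma~\ref{lem:double} $j\geq1$ times to
$\nu(S)$, we get a surface $S'\subset\nu(S)$ with $[S']=2^j[S]$ and
$d(S')=2^jd(S)$. By Lemma~\ref{lem:handles}, $Z$ is built from $\nu(S')$ with
the same number $n$ of $1$-handles. Take $j$ so large that $d=d(S')\geq n$.
After adding cancelling pairs and reordering, we may assume that there are
exactly $d$ handles of index one and that they are attached first.

Extend their cores to arcs with ends on $S'$. Let $G$ be the oriented surface
obtained by tubing $S'$ along these arcs, so that $\la(G)=-c\cdot G$. Let
$E_1,\ldots,E_d$ be the meridian disks of the tubes. The union of $S'$ and the
solid tubes collapses to the union of $S'$ and the arcs. It also collapses to
$G\cup E_1\cup\cdots\cup E_d$. Hence these two complexes have the same regular
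neighborhood. It follows that $Z$ is obtained from $\nu(G)$ by attaching
$2$-handles with cores $E_i$, and then further $2$- and $3$-handles. Let $C$ be
the union of $\nu(G)$ and the $2$-handle with core $E_1$.

\smallskip\noindent\emph{Step 2: $C$ is a cap of an overtwisted contact
structure.}
By Example~\ref{exa:bundle} and Lemma~\ref{lem:double}, $\nu(G)$ is a cap of
$\xi_G$. The curve $\del E_1$ does not separate $G$. So we can choose the
section $s$ in Example~\ref{exa:bundle} to be nonzero along this curve and to
point into $E_1$. The attaching circle $K\subset Y_G$ of the $2$-handle is then
a nonseparating curve on a page. The direction of the tube is a normal vector
field along $E_1$ which is tangent to $G$ along $\del E_1$. Hence the framing of
the handle is the page framing.

After an isotopy of $\xi_G$, the knot $K$ is Legendrian and its contact framing
is the page framing. Let $K'$ be a Legendrian push-off of $K$. Let $K''$ be a
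Legendrian stabilization of $K$, formed in a neighborhood of $K$ which misses
$K'$. The framing of the handle exceeds the contact framing of $K''$ by one. So
contact $(+1)$-surgery on $K''$ gives a contact structure $\xi$ on $Y=-\del C$.
Since Legendrian surgery on the dual knot undoes this surgery \cite{DG}, the
manifold $C-\Int\nu(G)$ is a Weinstein cobordism from $(Y,\xi)$ to
$(Y_G,\xi_G)$. By Corollary~\ref{cor:weinstein}, $C$ is a cap of $\xi$.

The knot $K'$ is a framing curve of the surgery, so it bounds a disk in $Y$. The
framing given by this disk is the page framing, which is the contact framing of
$K'$. Thus $K'$ is a Legendrian unknot with Thurston--Bennequin number $0$, and
$\xi$ is overtwisted.

\smallskip\noindent\emph{Step 3: extension over $Z$.}
The structure $J_G$ extends over the Weinstein handle to an almost complex
structure $J$ on $C$ whose complex tangencies on $Y$ are homotopic to $\xi$.
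Since $C\simeq G\cup E_1$, evaluation on $G$ is an isomorphism
$H^2(C;\Z)\to\Z$. We have $c_1(J)\cdot G=-\la(G)=c\cdot G$, so $J$ induces the
spin$^c$ structure $\mathfrak s|C$. Therefore $J$ is given by a nowhere zero
section of the positive spinor bundle of $\mathfrak s$ over $C$. This bundle has
real rank four and $(Z,C)$ has only $2$- and $3$-handles, so the section
extends. We obtain an almost complex structure $J$ on $Z$ inducing
$\mathfrak s|Z$.

Gluing $Z$ to an almost complex filling of its boundary gives a closed almost
complex manifold, on which $c_1^2=2\chi+3\si$. Hence the complex tangencies on
$S^3=-\del Z$ have
\[
d_3=-\tfrac14\bigl(c^2-2(\chi(X)-1)-3\si(X)\bigr)=q-\tfrac12 .
\]
Now $W=Z-\Int C$ is a cobordism from $S^3$ to $Y$ built from $1$- and
$2$-handles. By Theorem~\ref{thm:eli}(2) it is a Weinstein cobordism from
$\xi_q$ to an overtwisted contact structure homotopic to $\xi$. By
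Theorem~\ref{thm:eli}(1) the latter is isotopic to $\xi$. So
Corollary~\ref{cor:weinstein} shows that $Z=W\cup C$ is a cap of $\xi_q$. Its
fiber is obtained from $G$ by doubling, which preserves the equality
$\la(G)=-c\cdot G$.
\end{proof}

\subsection*{Pencils on closed $4$-manifolds}
It remains to fill in the ball. For $q\geq1$ let $P_q$ be a disk with $q$ holes,
and let $\gamma_1,\ldots,\gamma_q$ be curves parallel to the boundaries of the
holes. The open book
\[
\theta_q=(P_q,\ t_{\gamma_1}^{-1}\cdots t_{\gamma_q}^{-1})
\]
on $S^3$ is the sum of $q$ negative Hopf bands. It supports an overtwisted
contact structure with $d_3=q-\frac12$, that is, $\xi_q$ (see \cite{EF}). It
bounds the achiral Lefschetz fibration on $B^4$ with fiber $P_q$ and negative
vanishing cycles $\gamma_1,\ldots,\gamma_q$. Since these curves are disjoint, we
may put all $q$ critical points in the fiber over $0$.

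\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Suppose that (1) and (2) hold. By (2) there is a connected surface $S$ with
$[S]=mA$ and $\la(S)<m\kappa=-c\cdot S$. If $S\cdot S=1$, replace $S$ by the
resolution of two copies meeting at one point, which doubles both $[S]$ and
$\la(S)$. By Proposition~\ref{prop:punctured} and
Corollary~\ref{cor:weinstein}, the manifold $X-\Int B^4$ is a cap of
$\theta_q$. Gluing in the fibration on $B^4$ gives a pencil of type
$(A,\kappa)$ on $X$ with exactly $q$ negative critical points.

Conversely, take such a pencil, with regular fiber $F$ and $b$ base points.
Condition (1) follows from \eqref{eq:formal}. For (2), perturb the pencil so
that some fiber $G$ contains exactly one critical point, which is negative. Then
$G$ is an immersed surface of Euler characteristic $\chi(F)+2$ with one negative
double point. It has at most two components, and each passes through that point.

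Add two regular fibers $F'$ and $F''$, and perturb the union near the base
points to get $3b$ positive double points. On a component of $G$ containing a
base point, choose an arc from the negative double point to a point of
$G\cap F'$. Tubing along this arc removes these two double points of opposite
sign, and joins $F'$ to the other branch of $G$. Resolve the remaining $3b-1$
double points. The result is a connected oriented embedded surface $S$ with
$[S]=3[F]$ and
\[
\chi(S)=3\chi(F)+2-2-2(3b-1).
\]
So $\la(S)=3\la(F)-2$, and therefore $\la_X(A)<\kappa$.
\end{proof}

\begin{rem}
Theorem~\ref{thm:criterion} also distinguishes exotic pairs. A smooth sextic
$X_1\subset\CP^3$ is homeomorphic to $X_2=4K3\,\#\,9(S^2\times S^2)$. Taking
$c=0$ and for $A$ the class of a sphere of square $2$, we get a pencil on $X_2$
with six negative critical points and $|B|=2g(F)-2$. On $X_1$ the adjunction
inequality gives $\la_{X_1}(A)\geq0$ for all $A$. So every pencil on $X_1$ with
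a negative critical point has $|B|<2g(F)-2$.
\end{rem}

To deduce Theorem~\ref{thm:main} we fix $A$ and $c^2$, and let $c\cdot A$ tend
to $-\infty$.

\begin{lem}\label{lem:lattice}
Let $X$ be indefinite and let $q$ satisfy \eqref{eq:parity}. Assume that
$b_2(X)\geq3$, or that $b_2(X)=2$ and $q=2-b_1(X)$. Then there are a class $A$
with $A\cdot A\geq2$ and characteristic classes $c_n$ with
$c_n^2=2\chi(X)+3\si(X)-4q$ and $c_n\cdot A\to-\infty$.
\end{lem}

\begin{proof}
Let $\Lambda$ be the intersection lattice and put $M=2\chi(X)+3\si(X)-4q$. By
\eqref{eq:parity} we have $M\equiv\si(X)\pmod8$. It suffices to find infinitely
many characteristic vectors of square $M$. Indeed, the vectors of square at
least $2$ span $\Lambda\otimes\Q$. So one of them has unbounded pairing with
these vectors, and we may change signs and pass to a subsequence.

By the classification of indefinite forms,
$\Lambda=\Lambda_0\oplus\Lambda_1$, where $\Lambda_0$ is the hyperbolic plane
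if $\Lambda$ is even and $\langle1\rangle\oplus\langle-1\rangle$ if $\Lambda$ is
odd. Let $e\in\Lambda_0$ be the isotropic vector $(1,0)$, respectively $(1,1)$.

If $b_2(X)=2$, then $M=0$. In this case we take the even, respectively odd,
multiples of $e$.

If $b_2(X)\geq3$, choose a characteristic vector $c_0$ whose component in
$\Lambda_0$ is $(0,2)$, respectively $(3,1)$. Then $c_0\cdot e=2$. Choose also a
nonzero $y\in\Lambda_1$. The vectors $c_0+2ny+2je$ are characteristic, with
square $(c_0+2ny)^2+8j$. As $(c_0+2ny)^2\equiv\si(X)\equiv M\pmod8$, for every
$n$ there is a $j$ for which this square is $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose orthogonal classes $A$ and $A'$ with $A\cdot A>0>A'\cdot A'$, and a
characteristic class $c$ with $-c\cdot A>\la_X(A)$. Adding a large even multiple
of the dual of $A'$ to $c$ makes $c^2<2\chi(X)+3\si(X)$ without changing
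$c\cdot A$. So $X$ has a pencil by Theorem~\ref{thm:criterion}.

If $q\geq1$ satisfies the assumptions of Lemma~\ref{lem:lattice}, then
$-c_n\cdot A>\la_X(A)$ for large $n$. Hence there is a pencil with exactly $q$
negative critical points. This proves the last assertion. It also shows that if
$b_2(X)\geq3$ or $b_1(X)\leq1$, then the element of $\{1,2\}$ satisfying
\eqref{eq:parity} is realized. By \eqref{eq:parity}, the only possible smaller
value is $0$, and it occurs exactly when $X$ is symplectic.
\end{proof}

\section{Stein fillings and exotic pairs}\label{sec:stein}

Consider a Lefschetz fibration over the disk with bounded fibers, positive
critical points and homologically nontrivial vanishing cycles. Its total space
is a Stein domain \cite{LP, AO}, which fills the contact structure supported by
the boundary open book \cite{Pl}.

Every cap contains such a fibration. Let $(C,f)$ be a cap of an open book with
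page $P$ and monodromy $\varphi$. Let $\Si$ be $P\cup Q$ with small disks around
the base points removed. Let $V\subset\widehat C$ be the part lying over the
complement of a small disk around $0$, with small balls around the base points
removed. Then $V$ is a Lefschetz fibration over a disk with fiber $\Si$. Its
critical points are positive by (C1), and its vanishing cycles are homologically
nontrivial in $\Si$ by (C3). The monodromy around the small disk is $\varphi$,
extended by the identity, and the total monodromy of a pencil is $t_\del$.
Hence
\begin{equation}\label{eq:stein}
V\text{ is a Stein filling of the contact manifold supported by }
(\Si,\ t_\del\,\varphi^{-1}).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:stein}]
Take the class $A$ of Lemma~\ref{lem:lattice}, and represent it by a connected
surface $S_i\subset X_i$ for each $i$. By the same lemma there is one
characteristic class $c$ with $c^2=2\chi+3\si-4q$ and $\la(S_i)<-c\cdot A$ for
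all $i$. By Proposition~\ref{prop:punctured} and Corollary~\ref{cor:weinstein},
each $X_i-\Int B^4$ is a cap of $\theta_q$. After further applications of
Lemma~\ref{lem:double}, all fibers represent the same class $2^kA$. They then
have the same genus and the same number of base points.

The curves $\gamma_1,\ldots,\gamma_q\subset P_q$ have connected complement in
each fiber, because $Q$ is connected. So the configurations
$(\Si,\gamma_1,\ldots,\gamma_q)$ obtained for different $i$ are diffeomorphic.
The vanishing cycles of the cap factor
$t_\del\,t_{\gamma_1}\cdots t_{\gamma_q}$ into right-handed twists, which
proves (1).

Fill in $B^4$ with all $q$ negative critical points over $0$. The fiber over $0$
is then a connected immersed surface with $q$ negative double points. Its genus
and self-intersection number do not depend on $i$, so neither does its regular
neighborhood $N$. The complement of $N$ in $X_i$ is the fibration $V$ of the
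$i$-th cap, and (2) follows from \eqref{eq:stein}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
Choose a connected surface $S$ with $S\cdot S\geq2$ and a characteristic class
$c$ with $-c\cdot S>\la(S)$. By Proposition~\ref{prop:punctured},
$Z=X-\Int B^4$ is a cap of some open book $\theta$ on $S^3$. Identify
$(-\infty,0]\times S^3$ with $B^4-\{0\}$ by setting $t=1-1/|v|$ for $v\in B^4$.
This identifies $\widehat Z$ with $X-\{p\}$, where $p$ is the center of the
ball, and there
\[
f(v)=e^{1-1/|v|}\,\theta(v/|v|).
\]
This map extends smoothly over $p$, and its zero set in $B^4$ is the cone on the
binding. The fiber through $p$ is the union of this cone and $Q$. The complement
of its regular neighborhood is Stein by \eqref{eq:stein}.
\end{proof}

\section{Appendix: the calculation with the pencil of conics}\label{sec:appendix}

We construct the model used in Section~\ref{sec:caps}. Recall that
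$N_\tau=\{|w|^2\leq\tau^2(|x|^2+|y|^2)\}$ and $\ell_z=\{y=zx\}$. Fix a smooth
function $\rho\co\CP^2\to[0,1]$ which equals $1$ near $N_2$ and has support in
$\Int N_3$. Put $v=w-y$, and for $\ep>0$ define
\[
h=\frac{xv-\ep\rho\,y^2}{wv+\ep\rho\,x^2}.
\]
Outside the support of $\rho$ we have $h=x/w$.

\begin{lem}\label{lem:model}
For sufficiently small $\ep$ the following hold.
\begin{enumerate}[\rm (1)]
\item On $N_2$ the map $h$ is a pencil of conics with four distinct base points,
all in $\Int N_2$, and with nondegenerate critical points. The fiber
$h^{-1}(\infty)$ is a smooth conic in $\Int N_2$. Outside $\Int N_2$ neither $h$
nor its restriction to any $\ell_z$ with $|z|\leq1$ has critical points.
\item The projection $z$ maps $h^{-1}(0)\cap N_2$ diffeomorphically onto a disk
containing $\{|z|\leq1\}$. The rest of $h^{-1}(0)\cap N_3$ is an annulus on
which $|z|>1$.
\item The function $(|x|^2+|y|^2)/|w|^2$ has no finite local maximum on any
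branch of a fiber of $h$.
\item The line $\ell_0$ misses the base points and critical points of $h$, and
is transverse to $h^{-1}(\infty)$. The real region
\[
R=\{[x:y:w]\in N_3\mid x,y,w\geq0,\ xv\geq\ep\rho\,y^2\}
\]
is bounded by arcs in $\del N_3$, $\ell_0$ and $h^{-1}(0)$, and contains no base
points. The function $h|R$ takes values in $[0,\infty)$ and has no critical
points. Its restriction to $R\cap\ell_0$ has exactly one critical point. This is
a nondegenerate maximum, and $\del h/\del z<0$ there.
\end{enumerate}
\end{lem}

\begin{proof}
In the chart $w=1$, the complement of $\Int N_2$ is the ball
$\Omega=\{|x|^2+|y|^2\leq\frac14\}$, on which $|v|\geq\frac12$. So on $\Omega$
the denominator of $h$ does not vanish, and $h$ converges to the coordinate $x$
in the $C^\infty$ topology as $\ep\to0$. The same is true with $\rho$ replaced
by $1$. In the chart $x=1$ we have $y=z$ and $w=v+z$, so on $N_2$
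\begin{equation}\label{eq:affine}
h=\frac{v-\ep z^2}{v^2+zv+\ep}.
\end{equation}

(1) The conics $xv=\ep y^2$ and $wv=-\ep x^2$ are smooth. They have no common
point in $\Omega$ or on the line $x=0$. Their common points are therefore given
by $v=\ep z^2$ and
\[
\ep z^4+z^3+1=0,
\]
and this polynomial has four distinct roots for small $\ep$. A pencil of conics
through four distinct points of a smooth conic has three singular members, each
a pair of distinct lines. The remaining claims follow from the convergence on
$\Omega$.

(2) The conic $xv=\ep y^2$ is parametrized by $z\in\CP^1$. Both this conic and
$h^{-1}(0)$ meet $\Omega$ in a disk close to $\{x=0\}$. On these disks
$|x|\leq2\ep|y|^2\leq\ep|y|$, so $|z|\geq1/\ep$. This gives the claim.

(3) In the chart $w=1$ the function is $|x|^2+|y|^2$, which is strictly
plurisubharmonic. So it has no local maximum on a branch of a holomorphic curve.
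The same holds on the fibers of $h$ in $\Omega$, which are uniformly $C^2$-close
to complex lines.

(4) On $\ell_0\cap N_2$ we have $h=v/(v^2+\ep)$. This has no points of
indeterminacy and has two simple poles. Its critical points $v=\pm\sqrt\ep$ are
nondegenerate. By \eqref{eq:affine} we have $\del h/\del z=-h^2\neq0$ at both of
them. Only $v=\sqrt\ep$ lies in $R$, and it is a maximum of $h|R\cap\ell_0$.

On $R\cap N_2$ we have $x>0$, and in the chart $x=1$ the region is given by
$z\geq0$ and $v\geq\ep z^2$. There the denominator in \eqref{eq:affine} is
positive and the numerator is nonnegative. Where $v>\ep z^2$, the numerator is
positive and nonincreasing in $z$, while the denominator has $z$-derivative
$v>0$. So $\del h/\del z<0$. Where $v=\ep z^2$ we have $h=0$ and
$\del h/\del v>0$.

Finally, $R\cap\Omega$ is given by $y\geq0$ and $h\geq0$. There $h$ is close to
$x$, so neither $h|R$ nor its restriction to $\{y=0\}$ has critical points.
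\end{proof}

\end{document}
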